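# Counting the characteristic blow-up points of the one-dimensional semilinear wave equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Merle and Zaag proved that the characteristic points of a blow-up solution of $u_{tt}=u_{xx}+|u|^{p-1}u$ are isolated. We bound their number, with multiplicity, by a scale-invariant inequality that is linear in $\int(|u_0'|^2+|u_1|^2)$ and optimal up to the constant. We also show that a small perturbation of the data cannot increase this number. Both results hold for real and complex solutions. For real solutions the parity of the number is preserved, two-soliton points are structurally stable, and generically no others occur. The main tool is a monotonicity formula with several centres.

## 1. Introduction

Let $p>1$. We consider real or complex solutions of
$$u_{tt}=u_{xx}+|u|^{p-1}u,\qquad (u,u_t)|_{t=0}=(u_0,u_1)\in H^1_{\rm loc,u}\times L^2_{\rm loc,u}(\mathbb R). \tag{1}$$
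A blow-up solution is defined on $D=\{0\le t<T(x)\}$, where $T$ is finite and 1-Lipschitz. A point $x_0$ is *non-characteristic*, written $x_0\in\mathcal R$, if $T(x)\ge T(x_0)-\delta|x-x_0|$ near $x_0$ for some $\delta<1$. Otherwise it is *characteristic*, written $x_0\in\mathcal S$.

At each $x_0$ the solution resolves into $k(x_0)\ge1$ solitons with alternating signs, and $k(x_0)\geq2$ exactly on $\mathcal S$ (see §2). Define the *multiplicity* and the counting function by
$$m(x)=k(x)-1,\qquad \mathcal N_u(I)=\sum_{x\in I}m(x).$$
A characteristic point is *simple* if $m=1$.

### Previous results

Merle and Zaag proved that characteristic points exist and that $\mathcal S$ has empty interior [MZ3]. They then proved that **$\mathcal S$ is locally finite** [MZ4]. Côte and Zaag [CZ] refined the asymptotics at a characteristic point and showed that every $k\ge2$ occurs. The theory has been extended to radial solutions away from the origin [MZ5], to perturbed equations [HZ], and to complex solutions by Azaiez, Jendrej and Zaag [AJZ]. See [Z] for a 2026 survey.

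To my knowledge, local finiteness is the best available result on the size of $\mathcal S$. It gives no bound in terms of the data, because the radius of isolation depends on the point and on the solution. The energy bound of [MZ3, Corollary 7] controls $k(x)$ at one point at a time.

The non-characteristic part of the blow-up curve is stable under perturbation of the data [MZ2, KL]. For $\mathcal S$, it is known that *at least one* characteristic point persists between two non-characteristic points of opposite signs [MZ3, Theorem 2].

### New results

**Theorem 1 (counting inequality).** *There is a constant $C_p$, depending only on $p$, such that for every real or complex blow-up solution and every $X\subset\mathcal S$,*
$$\sum_{x\in X}\frac{k(x)-1}{T(x)^{\frac{p+3}{p-1}}}\le C_p\int_U\big(|u_0'|^2+|u_1|^2\big)\,dx,\qquad U=\bigcup_{x\in X}\big(x-T(x),\,x+T(x)\big). \tag{2}$$
*Conversely, let $t_n>0$ satisfy $\sum t_n^{-\frac{p+3}{p-1}}<\infty$. Then some real solution has distinct characteristic points $x_n$ with $T(x_n)=t_n$ and*
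$$\int_{\mathbb R}(|u_0'|^2+|u_1|^2)\,dx=C_p'\sum t_n^{-\frac{p+3}{p-1}}.$$

Taking $X=\mathcal S\cap I$ with $I$ bounded recovers the main theorem of [MZ4], now with a uniform bound. The inequality also shows that, on the whole line, at most $C_p\,t^{\frac{p+3}{p-1}}\int(|u_0'|^2+|u_1|^2)$ characteristic points have $T(x)\le t$, counted with multiplicity.

**Theorem 2 (perturbation of the data).** *Let $u$ be a real or complex blow-up solution and $I$ a compact interval. If the data of $\tilde u$ are close enough to those of $u$ in $H^1_{\rm loc}\times L^2_{\rm loc}$, then $\tilde u$ blows up and the following hold.*

*(a) $\mathcal N_{\tilde u}(I)\le\mathcal N_u(I)$.*

*(b) If $u,\tilde u$ are real and the endpoints of $I$ are non-characteristic for $u$, then $\mathcal N_{\tilde u}(I)\equiv\mathcal N_u(I)\pmod 2$.*

In particular, near a simple characteristic point of a real solution, every nearby real solution has *exactly one* characteristic point, and that point is simple.

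**Theorem 3 (genericity).** *Consider real solutions. Fix a positive $\phi\in H^1_{\rm loc,u}$, and let $u^\varepsilon$ have data $(u_0+\varepsilon\phi,u_1)$.*

*(a) For all but countably many $\varepsilon\in\mathbb R$, every characteristic point of $u^\varepsilon$ is simple.*

*(b) For each compact interval $I$, the data whose characteristic points in $I$ are all simple form an open dense subset of the set of blow-up data.*

*(c) A characteristic point of even multiplicity disappears under some arbitrarily small perturbations. If $m=2$, other arbitrarily small perturbations split it into exactly two simple points.*

Thus a characteristic point survives all small real perturbations if and only if its multiplicity is odd, like a real zero of a polynomial.

### Method

The proof in [MZ4] uses modulation theory near a sum of generalized solitons. We instead apply the Lyapunov functional of Antonini and Merle [AM] at $N$ blow-up points at once, each on its own Lorentzian Voronoi cell. Energy can be created on the interfaces between cells. We show that, apart from an explicit term at the initial time, the total created is at most the energy of $N-1$ solitons. In the real case the proof of Theorem 1 does not use [MZ4].

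We also use the positivity of the fundamental solution, as did Caffarelli and Friedman [CF].

## 2. Notation and quoted results

Identify $\mathbb C$ with $\mathbb R^2$, with scalar product $u\cdot v$. Put
$$a=\frac2{p-1},\qquad f(u)=|u|^{p-1}u,\qquad F(u)=\frac{|u|^{p+1}}{p+1},\qquad \kappa_0^{p-1}=a(a+1).$$
Then $a(p+1)=2a+2$ and $\frac{p+3}{p-1}=2a+1$.

For a vertex $z=(x_0,T_0)$, let $\Delta_z=\{0\le t<T_0-|x-x_0|\}$ and
$$\sigma=T_0-t,\qquad y=x-x_0,\qquad \rho=\sigma^2-y^2.$$
In $\Delta_z$ we also write
$$\tau=\sqrt\rho,\qquad (\sigma,y)=\tau(\cosh\xi,\sinh\xi),\qquad v=\tau^au.$$

The similarity variables are $w(Y,s)=\sigma^au$, $Y=y/\sigma$, $s=-\log\sigma$. The Lyapunov functional is
$$E_z(t)=\int_{-1}^1\Big(\tfrac12|w_s|^2+\tfrac12(1-Y^2)|w_Y|^2+\tfrac{a(a+1)}2|w|^2-F(w)\Big)(1-Y^2)^a\,dY.$$
The energy norm is given by
$$\|q\|_{\mathcal H}^2=\int_{-1}^1\big(|q_1|^2+(1-Y^2)|q_1'|^2+|q_2|^2\big)(1-Y^2)^a\,dY.$$
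The solitons $\kappa(d,Y)=\kappa_0(1-d^2)^{a/2}(1+dY)^{-a}$, $|d|<1$, all have energy
$$E_*=a\kappa_0^2\int_0^\infty\operatorname{sech}^{2a+2}\eta\,d\eta.$$

We quote four results. In them, $w$, $v$ and $E_z$ refer to the vertex $z=(x_0,T(x_0))$.

**(K1) Soliton resolution.** For each $x_0$ there are $k=k(x_0)\ge1$, $\theta=\theta(x_0)$ with $|\theta|=1$, and continuous functions $\zeta_j(s)$ with $\zeta_{j+1}-\zeta_j\to\infty$, such that as $s\to\infty$
$$\Big\|(w,w_s)-\theta\Big(\sum_{j=1}^k(-1)^{j-1}\kappa(-\tanh\zeta_j),0\Big)\Big\|_{\mathcal H}\to0,\qquad E_z\to kE_*.$$
Moreover $k\ge2$ if and only if $x_0\in\mathcal S$. For real solutions see [MZ1, Corollary 4] and [MZ3, Theorem 6]. For complex solutions see [Az] and [AJZ, Theorem 1].

Since $\|(1-Y^2)^{a/2}q_1\|_\infty\le C\|q\|_{\mathcal H}$ [MZ1], it follows that
$$\sup_{\xi\in\mathbb R}\Big|v-\theta\kappa_0\sum_{j=1}^k(-1)^{j-1}\operatorname{sech}^a(\xi-\zeta_j(s))\Big|\to0. \tag{3}$$

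**(K2)** The set $\mathcal S$ has empty interior ([MZ3, Proposition 5]; [AJZ, Theorem 2] in the complex case).

An interior point of a segment on which $T$ has slope $\pm1$ is characteristic. Hence
$$|T(x)-T(x')|<|x-x'|\qquad\text{for }x\ne x'. \tag{4}$$
In particular $\overline{\Delta_z}\setminus\{z\}\subset D$.

The next two results concern real solutions. They are used only for Theorems 2(b) and 3(c).

**(K3) Trapping.** There is $\epsilon_0>0$ with the following property. If $\|(w,w_s)(s_0)-\theta(\kappa(d),0)\|_{\mathcal H}\le\epsilon_0$ for some $s_0$, $|d|<1$ and $\theta=\pm1$, then $x_0\in\mathcal R$ and $\theta(x_0)=\theta$. See [MZ1, Theorem 3] and [MZ4, Proposition 1.2(ii)].

**(K4) Signs near a characteristic point.** Let $x_0\in\mathcal S$ and let $x$ be close to $x_0$. Then $\theta(x)=\theta(x_0)$ if $x<x_0$, and $\theta(x)=(-1)^{m(x_0)}\theta(x_0)$ if $x>x_0$.

This is contained in [MZ4, §3.2, Step 2]. With the normalization $\theta(x_0)=-1$, it is shown there that the hypothesis of (K3) holds with $\theta=-1$ at every $x<x_0$ close to $x_0$. The other side follows by reflection.

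We also use two elementary facts.

*Local theory.* The solution depends continuously on the data in $H^1_{\rm loc}\times L^2_{\rm loc}$ near each compact subset of $D$, both uniformly and in $H^1\times L^2$ on horizontal sections. Smooth data give $C^2$ solutions.

*Positivity.* We have $u=u_L+\mathcal Kf(u)$, where $u_L$ is the free wave and $\mathcal Kh(P)=\frac12\iint_{\Delta_P}h$. If a continuous real function satisfies $h=h_L+\mathcal K(Vh)$ in a cone, with $h_L>0$ and $V\ge0$, then $h>0$. To see this, consider an earliest zero in a closed backward cone.

## 3. A monotonicity formula with several centres

### 3.1. One centre

We first put the Antonini–Merle identity in divergence form. Let $u$ be a $C^2$ solution and set
$$e=\tfrac12|u_t|^2+\tfrac12|u_x|^2-F(u),\qquad \Pi=e+2F(u),\qquad J=u_t\cdot u_x.$$
Then $e_t=J_x$ and $J_t=\Pi_x$. For a vertex $z$ define
$$A^0=\sigma e-yJ-a\,u\cdot u_t,\qquad A_z=\rho^aA^0+a^2\sigma\rho^{a-1}|u|^2,$$
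$$B^0=\sigma J-y\Pi-a\,u\cdot u_x,\qquad B_z=\rho^aB^0+a^2y\rho^{a-1}|u|^2.$$
With $Zu=yu_x-\sigma u_t$ and $W=|u_t|^2-|u_x|^2+2F(u)$, direct computation gives
$$\partial_tA^0-\partial_xB^0=-aW,\qquad \sigma A^0-yB^0=|Zu|^2+a\,u\cdot Zu-\tfrac12\rho W,$$
$$\partial_t(\sigma\rho^{a-1}|u|^2)-\partial_x(y\rho^{a-1}|u|^2)=-2\rho^{a-1}(a|u|^2+u\cdot Zu).$$
Since $\rho_t=-2\sigma$ and $\rho_x=-2y$, these combine to give
$$\partial_tA_z-\partial_xB_z=-2a\rho^{a-1}|Zu+au|^2\qquad\text{in }\Delta_z. \tag{5}$$

The sides of $\Delta_z$ contribute nothing when (5) is integrated. Indeed, on the rays $|y|=(1-\epsilon)\sigma$ the flux is $B_z-(y/\sigma)A_z$. The terms containing $\rho^{a-1}$ cancel in this expression, and the rest is $O(\epsilon^a)$.

We also have $E_z(t)=\int_{|y|<\sigma}A_z\,dx$. By scaling it suffices to check this for $\sigma=1$. Then $w_s=u_t-yu_x-au$, and the integrand of $E_z$ equals
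$$\rho^a\big(A^0+ay\,u\cdot u_x+(a^2+\tfrac a2)|u|^2\big).$$
Integrating the middle term by parts gives the claim.

We modify the density by an exact derivative:
$$H_z=A_z+\frac a2\,\partial_x\big(\xi\rho^a|u|^2\big)\quad\text{in }\Delta_z,\qquad H_z=0\quad\text{elsewhere}.$$
Since $\xi\rho^a$ vanishes on the sides of the cone, $\int H_z\,dx=E_z(t)$. Using $\xi_x=\sigma/\rho$, we find
$$H_z=\rho^a\big(\sigma e-yJ-a\,u\cdot u_t+a\xi\,u\cdot u_x\big)+\rho^{a-1}\big((a^2+\tfrac a2)\sigma-a^2y\xi\big)|u|^2. \tag{6}$$
Now $y\xi\ge0$ and $\max(1,|\xi|)\le\cosh\xi=\sigma/\tau$. Young's inequality therefore gives
$$H_z\le2\sigma\rho^a\big(|u_t|^2+|u_x|^2\big)+\tfrac{a(3a+1)}2\,\sigma\rho^{a-1}|u|^2. \tag{7}$$

### 3.2. Several centres

Let $X=\{x_1<\dots<x_N\}$, $T_i=T(x_i)$ and $z_i=(x_i,T_i)$. A subscript $i$ refers to the vertex $z_i$. For $t<\min T_i$, put
$$H_X(x,t)=H_{z_i}(x,t),\qquad\text{where }i\text{ maximizes }\rho_i(x,t).$$
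For fixed $t$, ties occur at only finitely many $x$.

**Proposition 4.** *For every blow-up solution, every finite nonempty $X\subset\mathbb R$, and every $0\le t_0<\min T_i$,*
$$\Big(1+\sum_{x\in X}m(x)\Big)E_*\le\int_{\mathbb R}H_X(x,t_0)\,dx. \tag{8}$$

The interfaces will be controlled by a one-dimensional inequality. For $\eta>0$ and $v\in\mathbb C$ set
$$\psi(\eta,v)=a|v|^2\tanh\eta-a\kappa_0^2\int_0^\eta\operatorname{sech}^{2a+2},\qquad \Psi(\eta,v)=\sup\sum_l\psi(\eta_l,v).$$
The supremum is over all finite decompositions $\eta=\sum\eta_l$ with $\eta_l>0$. By definition,
$$-E_*\le\Psi(\eta,v)\le a\eta|v|^2,\qquad \Psi(\eta+\tilde\eta,v)\ge\Psi(\eta,v)+\Psi(\tilde\eta,v). \tag{9}$$

**Lemma 5.** *Let $v\in C^1([\eta_-,\eta_+];\mathbb C)$ with $\eta_->0$, and put*
$$L=|v'\sinh\eta+av\cosh\eta|^2+2F(v)-2a^2|v|^2.$$
*Then*
$$\int_{\eta_-}^{\eta_+}L\,d\eta\ge\Psi(\eta_+,v(\eta_+))-\Psi(\eta_-,v(\eta_-)).$$

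*Proof.* Fix finitely many $\lambda_l>0$ with $\sum\lambda_l=1$. Put $\beta(\eta)=\sum\tanh(\lambda_l\eta)$ and $b_l=\operatorname{sech}^2(\lambda_l\eta)$. Then
$$\tanh\eta\le\beta\le\eta\le\sinh\eta\cosh\eta,\qquad \beta'=\sum\lambda_lb_l\ge\operatorname{sech}^2\eta.$$
With $V=v'\sinh\eta+av\cosh\eta$, we have
$$2a\beta\,v\cdot v'=\frac{2a\beta}{\sinh\eta}\,v\cdot V-2a^2\beta|v|^2\coth\eta\le|V|^2+a^2|v|^2\Big(\frac{\beta^2}{\sinh^2\eta}-2\beta\coth\eta\Big).$$
The last bracket decreases in $\beta$ for $\beta\le\sinh\eta\cosh\eta$. It is therefore at most its value at $\beta=\tanh\eta$, which is $\operatorname{sech}^2\eta-2\le\beta'-2$. Hence
$$(a\beta|v|^2)'\le|V|^2-2a^2|v|^2+a(a+1)\beta'|v|^2.$$

For $b\ge0$, maximizing over $|v|$ gives
$$a(a+1)b|v|^2-2F(v)\le a\kappa_0^2b^{a+1}.$$
Averaging this over $b=b_l$ with weights $\lambda_l$, we obtain
$$\frac d{d\eta}\sum_l\psi(\lambda_l\eta,v(\eta))=(a\beta|v|^2)'-a\kappa_0^2\sum_l\lambda_lb_l^{a+1}\le L.$$
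Integrate, bound the sum at $\eta_-$ by $\Psi$, and take the supremum over $(\lambda_l)$. ∎

*Proof of Proposition 4.* The argument uses the solution only near the cones $\Delta_i$. After a time translation we may take $t_0=0$.

**Step 1: the cells.** By (4), $T_i+x_i$ is strictly increasing in $i$ and $T_i-x_i$ is strictly decreasing. Let $\Omega=\bigcup\Delta_i$ and
$$C_i=\{P\in\Delta_i:\ \rho_i(P)\ge\rho_j(P)\text{ for all }j\}.$$
The differences $\rho_i-\rho_j$ are affine, so the cells $C_i$ are convex polygons. They cover $\Omega$, because no $\Delta_j$ meets the forward cone of any $z_i$.

Since $\rho_j(z_i)<0$ for $j\ne i$, for small $r>0$ the tip $\Delta_i\cap\{t\ge T_i-r\}$ lies in $C_i$, at positive distance from the other cells.

For $i<j$, call $C_i\cap C_j$ the *edge* $(i,j)$ if it contains more than one point. It is a segment of a line with velocity
$$\frac{dx}{dt}=c=\frac{T_j-T_i}{x_j-x_i}\in(-1,1),$$
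and it has $C_i$ on its left. On this edge $\tau_i=\tau_j=\tau$, so $v=\tau^au$ is unambiguous. Put $\eta=\frac12(\xi_i-\xi_j)>0$.

Suppose that $P\in\Omega$ belongs exactly to the cells $i_1<\dots<i_n$, with $n\ge2$. Moving from $P$ by $(h,h')$ changes the corresponding $\rho_i$ by
$$-2\Big(hy_i+h'\sqrt{\tau^2+y_i^2}\Big)+\text{a term independent of }i.$$
For $h'<0$ this is strictly convex in $y_i$, so only $i_1$ and $i_n$ can be maximal. For $h'>0$ it is strictly concave, and $i_1,\dots,i_n$ are maximal in turn as $h$ increases.

Thus, if $n\ge3$ and $t>0$, the single edge $(i_1,i_n)$ arrives at $P$ from below and the edges $(i_l,i_{l+1})$ leave upwards. We call such a point a *junction*. At a junction, the incoming value of $\eta$ is the sum of the outgoing values.

The lower end of an edge is a junction or lies on $\{t=0\}$. Its upper end is a junction or lies outside $\Omega$. In the last case we call the edge *terminal*.

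At the upper end of a terminal edge $(i,j)$ we have $\rho_i=\rho_j=0$, so $t+x=T_i+x_i$ and $t-x=T_j-x_j$. This point would lie in $\Delta_l$ if $i<l<j$. Hence $j=i+1$, and there are at most $N-1$ terminal edges.

**Step 2: the flux through an edge.** Assume for now that $u$ is $C^2$. Consider an edge $(i,j)$ and let $\ell=x_j-x_i$. Its contribution to $\frac d{dt}\sum_l\int_{C_l(t)}A_l\,dx$ is
$$\Phi=(B_i-B_j)+c(A_i-A_j).$$
Since $y_i-y_j=\ell$ and $\sigma_i-\sigma_j=-c\ell$,
$$\Phi=-\ell\Big[\rho^a(\Pi+2cJ+c^2e)-a^2(1-c^2)\rho^{a-1}|u|^2\Big].$$
We have
$$\Pi+2cJ+c^2e=\tfrac12|u_t+cu_x|^2+\tfrac12|u_x+cu_t|^2+(1-c^2)F(u).$$
Dropping the second square gives
$$\Phi\le-\frac\ell2\rho^a|u_t+cu_x|^2-\frac{\ell(1-c^2)}{\rho}\big(F(v)-a^2|v|^2\big). \tag{10}$$

Put $\bar\xi=\frac12(\xi_i+\xi_j)$. The addition formulas give
$$\ell=2\tau\cosh\bar\xi\,\sinh\eta,\qquad c=-\tanh\bar\xi,\qquad \sigma_i+\sigma_j=\ell\coth\eta.$$
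So $\tau\sinh\eta$ is constant along the edge. Differentiating the third identity in $t$ gives $\dot\eta=2\sinh^2\eta/\ell>0$. We may therefore regard $v$ as a function of $\eta$ on the edge, and then
$$\frac{\ell(1-c^2)}\rho=2\dot\eta,\qquad \tau^a(u_t+cu_x)=\dot\eta\,(v'+av\coth\eta).$$
Thus (10) reads $\Phi\le-L\dot\eta$, with $L$ as in Lemma 5.

**Step 3: summation.** Integrate (5) over $C_i\cap\{t\le T_i-r\}$ and sum over $i$. The sides of the cones contribute nothing. The edge integrals converge, because $\rho$ vanishes to first order at the end of a terminal edge and $a>0$. We obtain
$$\sum_iE_{z_i}(T_i-r)\le\sum_i\int_{C_i\cap\{t=0\}}A_i\,dx-\sum_{\rm edges}\int L\,d\eta.$$

Apply Lemma 5 on each edge and use (9). At a junction, the incoming value of $\Psi$ is at least the sum of the outgoing values. At the end of a terminal edge, $\liminf\Psi\ge-E_*$. On $\{t=0\}$, $\Psi\le a\eta|v|^2$. Therefore
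$$-\sum_{\rm edges}\int L\,d\eta\le(N-1)E_*+\sum_{\text{lower ends on }\{t=0\}}a\eta|v|^2.$$

The last sum equals
$$\sum_i\int_{C_i\cap\{t=0\}}\frac a2\,\partial_x(\xi_i|v|^2)\,dx.$$
Indeed, at each interface on $\{t=0\}$, the value of $\xi$ drops by twice the sum of the values of $\eta$ on the edges starting there. The other endpoints of the cells have $\rho=0$ and contribute nothing. Hence
$$\sum_iE_{z_i}(T_i-r)\le(N-1)E_*+\int H_X(x,0)\,dx. \tag{11}$$

The proof of (11) uses the equation only on $\bigcup_i\big(\overline{\Delta_i}\cap\{t\le T_i-r\}\big)$, which is a compact subset of $D$. We may therefore remove the $C^2$ assumption by approximating the data, keeping $r$ and the vertices fixed.

Finally let $r\to0$. By (K1), the left side of (11) tends to $\sum k(x_i)E_*$. This gives (8). ∎

## 4. Proof of Theorem 1

We may assume that $X$ is finite. Let $g=(|u_0'|+|u_1|)\mathbf 1_U$. Constants depend only on $p$.

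**Step 1: a local bound.** For $b\in\mathbb R$ put
$$R=T(b),\qquad X_b=X\cap[b-R/4,\,b+R/4],\qquad n(b)=\sum_{x\in X_b}m(x).$$
Suppose that $X_b=\{x_1<\dots<x_N\}$ is not empty. Then $\frac34R\le T_i\le\frac54R$, and the base of each cone $\Delta_i$ contains $(b-R/2,b+R/2)$. The union of the bases is an interval
$$(b_-,b_+)\subset U\cap[b-\tfrac32R,\,b+\tfrac32R].$$

On this interval, $\rho=\max_i\rho_i(x,0)$ satisfies
$$\tfrac R2\operatorname{dist}(x,\{b_-,b_+\})\le\rho\le\min\big(\tfrac{25}{16}R^2,\ \tfrac52R\,T(x)\big).$$
The lower bound follows from $\rho\ge\max(\rho_1,\rho_N)$. The last upper bound uses $T_i-|x-x_i|\le T(x)$. In particular $\int_{b_-}^{b_+}\rho^{a-1}dx\le CR^{2a-1}$. Proposition 4 and (7) now give
$$n(b)\le CR^{a+1}\int_{b_-}^{b_+}T(x)^ag(x)^2\,dx+CR^{2a}\sup_{(b_-,b_+)}|u_0|^2. \tag{12}$$

**Step 2: the amplitude.** Let $G=\int_{b_-}^{b_+}g$. We claim that $|u_0|\le2G$ on $(b_-,b_+)$.

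Suppose not. After multiplying $u$ by a constant of modulus one, $u_0$ takes a real value $M>2G$ on this interval. By d'Alembert's formula, $|u_L-M|\le G$ in $\Delta_1$. Hence $\operatorname{Re}u_L\pm\operatorname{Im}u_L>0$ there. Positivity, with $V=|u|^{p-1}$, gives $\operatorname{Re}u\pm\operatorname{Im}u>0$ in $\Delta_1$.

But $k(x_1)\ge2$, so by (3) the function $v$ takes values arbitrarily close to both $\theta\kappa_0$ and $-\theta\kappa_0$. This forces $\operatorname{Re}\theta\pm\operatorname{Im}\theta=0$, which contradicts $|\theta|=1$.

**Step 3: integration in $b$.** Let $\mathcal M$ be the Hardy–Littlewood maximal operator. By (12) and Step 2, for every $b\in\mathbb R$,
$$\frac{n(b)}{T(b)^{2a+2}}\le\frac C{T(b)^{a+1}}\int_{|x-b|\le\frac32T(b)}T(x)^ag(x)^2\,dx+C\big(\mathcal Mg(b)\big)^2.$$
We integrate this in $b$.

A point $x\in X$ belongs to $X_b$ whenever $|b-x|\le T(x)/5$, and then $T(b)\le\frac65T(x)$. So the integral of the left side is at least $c\sum_{x\in X}m(x)T(x)^{-2a-1}$.

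If $|x-b|\le\frac32T(b)$, then $T(x)+|x-b|\le4T(b)$. By Fubini's theorem, the first term on the right contributes at most
$$C\int g(x)^2\,T(x)^a\int_{\mathbb R}\frac{db}{(T(x)+|x-b|)^{a+1}}\,dx\le C\int g^2.$$
The second term contributes at most $C\int g^2$, by the maximal theorem. This proves (2).

**Step 4: the converse.** By [MZ3, Theorem 2] and the symmetries of (1), some real solution has $0\in\mathcal S$ and $T(0)=1$. Cut off its data to obtain $(U_0,U_1)$, supported in $[-2,2]$ and unchanged on $[-1,1]$.

Any solution with these data on $[-1,1]$ agrees with the original one in $\Delta_{(0,1)}$. It therefore blows up at $(0,1)$ with the same $k\ge2$.

Choose $x_n$ so that the intervals $[x_n-2t_n,x_n+2t_n]$ are at mutual distance at least $1$, and take
$$(u_0,u_1)=\sum_n\Big(t_n^{-a}U_0\big(\tfrac{x-x_n}{t_n}\big),\ t_n^{-a-1}U_1\big(\tfrac{x-x_n}{t_n}\big)\Big).$$
Then $u_0$ is bounded and $\int(|u_0'|^2+|u_1|^2)=C_p'\sum t_n^{-2a-1}$. By scaling, $x_n\in\mathcal S$ and $T(x_n)=t_n$. ∎

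## 5. Proof of Theorem 2

In this section, $u^n$ denotes solutions whose data converge to those of $u$ in $H^1_{\rm loc}\times L^2_{\rm loc}$. Their blow-up times are $T^n(x)\in(0,\infty]$.

For real solutions and non-characteristic points, the following lemma is [MZ3, Proposition 2.1]. We give a proof that covers all cases.

**Lemma 6.** *$T^n\to T$ locally uniformly.*

*Proof.* By the Lipschitz bound, pointwise convergence suffices. The local theory gives $\liminf T^n(x_0)\ge T(x_0)=:T_0$.

Suppose that $T^n(x_0)>T_0+3\delta$ along a subsequence, with $\delta>0$. Then the three vertices
$$(x_0,T_0+2\delta),\qquad(x_0+\delta,T_0+2\delta),\qquad(x_0,T_0+3\delta)$$
lie in the domain of $u^n$. For each such vertex $z$, integrating (5) and approximating by smooth solutions gives
$$2a\iint_{\Delta_z}\rho^{a-1}|Zu^n+au^n|^2\le E_z[u^n](0)\le C.$$

On $\Delta=\Delta_{(x_0,T_0)}$ the three weights $\rho^{a-1}$ are bounded below. The three functions $Zu^n+au^n$ differ by $\delta u^n_x$ and $\delta u^n_t$. Hence $u^n$ is bounded in $H^1(\Delta)$, and so in $L^q(\Delta)$ for every $q<\infty$. Fatou's lemma gives $\iint_\Delta|u|^{p-1}<\infty$.

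On the other hand, $dx\,dt=\rho\,d\xi\,ds$, so (3) gives
$$\iint_\Delta|u|^{p-1}dx\,dt=\iint|v|^{p-1}d\xi\,ds=\infty.$$
This is a contradiction. ∎

**Lemma 7.** *For every $x_0$ there is $\delta>0$ such that $\mathcal N_{\tilde u}([x_0-\delta,x_0+\delta])\le m(x_0)$ whenever the data of $\tilde u$ are close enough to those of $u$.*

*Proof.* Put $k=k(x_0)$ and $z=(x_0,T(x_0))$. If the lemma fails, there are solutions $u^n$ as above and sets $X_n\subset[x_0-\frac1n,x_0+\frac1n]$ whose total multiplicity for $u^n$ is at least $k$. We may assume that each $X_n$ has the same number $N\le k$ of points. By Lemma 6, the corresponding vertices $z_i^n$ tend to $z$.

By (K1), we can fix $t_0<T(x_0)$ with $E_z(t_0)<(k+1)E_*$. By (4), the closed section of $\Delta_z$ at time $t_0$ lies in $D$. So $(u^n,u_t^n)(t_0)\to(u,u_t)(t_0)$ in $H^1\times L^2$ on a slightly larger interval.

Extend the coefficients in (6) by zero outside the cone. As $z_i^n\to z$, the coefficients containing $\rho^a$ converge uniformly, and the coefficient of $|u|^2$ converges in $L^1$. Therefore, at time $t_0$,
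$$\big\|H_{X_n}[u^n]-H_z[u]\big\|_{L^1}\le\sum_{i=1}^N\big\|H_{z_i^n}[u^n]-H_z[u]\big\|_{L^1}\to0.$$
Proposition 4, applied to $u^n$ and $X_n$, gives $(1+k)E_*\le E_z(t_0)$ in the limit. This contradicts the choice of $t_0$. ∎

*Proof of (a).* Cover $I$ by finitely many of the intervals from Lemma 7, with distinct centres in $I$, and add the inequalities. ∎

*Proof of (b).* Let $b\in\mathcal R$. By (K1), the hypothesis of (K3) holds at $b$ with $\epsilon_0/2$ in place of $\epsilon_0$, for some large $s_0$. By Lemma 6 and the local theory, it holds with $\epsilon_0$ for nearby points and nearby data. So being non-characteristic with a given sign is an open condition in the point and the data jointly.

In particular, $\theta$ is locally constant on $\mathcal R$. Together with (K4) and Theorem 1, this gives, for any $b_1<b_2$ in $\mathcal R$,
$$(-1)^{\mathcal N_u([b_1,b_2])}=\theta(b_1)\theta(b_2). \tag{13}$$
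The right side is unchanged by small perturbations of the data. ∎

## 6. Proof of Theorem 3

All solutions in this section are real. By positivity, $u^\varepsilon<u^{\varepsilon'}$ on their common domain when $\varepsilon<\varepsilon'$.

We say that a solution has a *positive soliton* at $x_0$ if one of the signs $(-1)^{j-1}\theta$ in (3) equals $+1$. A *negative soliton* is defined in the same way. A point is characteristic exactly when both kinds are present.

**Lemma 8.** *Let $u=u^\varepsilon$ and $\tilde u=u^{\varepsilon'}$ with $\varepsilon<\varepsilon'$, and let $T,\tilde T$ be their blow-up times.*

*(i) If $u$ has a positive soliton at $x_0$, then $\tilde T(x_0)<T(x_0)$.*

*(ii) If $\tilde u$ has a negative soliton at $x_0$, then $T(x_0)<\tilde T(x_0)$.*

*Proof.* Part (ii) is part (i) applied to $(-\tilde u,-u)$.

For (i), suppose that $\tilde T(x_0)\ge T_0:=T(x_0)$. Both solutions are then defined in $\Delta=\Delta_{(x_0,T_0)}$, where $h=\tilde u-u>0$. The functions $\tau^au$ and $\tau^a\tilde u$ are bounded in $\Delta$, by (3) and (4). (If $\tilde T(x_0)>T_0$, then $\tilde u$ itself is bounded.)

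Choose $\delta\in(0,\kappa_0)$ and $\lambda$ with
$$1<\lambda<p\,(1-\delta^{p-1}a^{-2}).$$
For $0\le t_1<T_0$, let
$$G(t_1)=\{(x,t)\in\Delta:\ t\ge t_1,\ \tau^au\ge\delta\}.$$
These sets are nonempty by (3), and $h/u$ is bounded on $G(0)$. The set $G(0)\cap\{t\le t_1\}$ is compact, because $u$ is bounded on $\Delta\cap\{t\le t_1\}$.

Integration in the null coordinates $\sigma\pm y$ gives $\mathcal K(\tau^{-a-2})\le a^{-2}\tau^{-a}$. Outside $G(0)$ we have $f(u)\le\delta^p\tau^{-a-2}$. Hence, on $G(0)$,
$$u\le C(t_1)+\delta^{p-1}a^{-2}u+\mathcal K\big(u^p\mathbf 1_{G(t_1)}\big).$$
Since $u\ge\delta(T_0-t)^{-a}$ on $G(0)$, there is $t_2=t_2(t_1)\in(t_1,T_0)$ such that
$$p\,\mathcal K\big(u^p\mathbf 1_{G(t_1)}\big)\ge\lambda u\qquad\text{on }G(t_2). \tag{14}$$
Also, $f$ is increasing on $\mathbb R$ and convex on $(0,\infty)$. Therefore
$$h\ge p\,\mathcal K\big(u^{p-1}h\,\mathbf 1_{G(0)}\big). \tag{15}$$

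Choose $\mu>0$ with $h>\mu u$ on $G(0)\cap\{t\le t_2(0)\}$. Then $h>\mu u$ on all of $G(0)$. Indeed, at an earliest point of failure, (14) and (15) would give $h\ge\lambda\mu u$.

Iterating (14) and (15) now gives times $t_n<T_0$ such that $h\ge\lambda^n\mu u$ on $G(t_n)$. This contradicts the boundedness of $h/u$. ∎

*Proof of (a).* Suppose that $u^\varepsilon$ has a point $x_0$ with $k\ge3$ and blow-up time $T_0$. By (3), for $t_0$ close to $T_0$ and small constants $c_j$, the curves
$$\gamma_j(t)=x_0+(T_0-t)\tanh(\zeta_j(s)+c_j),\qquad t_0\le t<T_0,\quad j=1,2,3,$$
satisfy $\gamma_1<\gamma_2<\gamma_3$, and $u^\varepsilon$ has the strict sign $(-1)^{j-1}\theta$ on $\gamma_j$.

Choose $t_0$ and the $c_j$ so that $t_0$ and all the $\gamma_j(t_0)$ are rational. Attach to $\varepsilon$ the label
$$(\theta,\ t_0,\ \gamma_1(t_0),\ \gamma_2(t_0),\ \gamma_3(t_0)).$$
There are countably many labels, so it suffices to show that different parameters have different labels.

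Suppose that two members $u<\tilde u$ of the family have the same label, with vertices $(x_0,T_0)$ and $(\tilde x_0,\tilde T_0)$. Replacing the pair by $(-\tilde u,-u)$ if necessary, we may assume that $\theta=1$.

Then $u>0$ on $\gamma_1$ and $\gamma_3$, while $\tilde u<0$ on $\tilde\gamma_2$. Since $u<\tilde u$, the curve $\tilde\gamma_2$ meets neither $\gamma_1$ nor $\gamma_3$. Thus
$$\gamma_1(t)<\tilde\gamma_2(t)<\gamma_3(t)\qquad\text{for }t_0\le t<\min(T_0,\tilde T_0).$$
So $\tilde\gamma_2$ stays in both backward cones. Letting $t\to\min(T_0,\tilde T_0)$ gives
$$|x_0-\tilde x_0|\le|T_0-\tilde T_0|.$$

On the other hand, Lemma 8 gives $\tilde T(x_0)<T_0$ and $T(\tilde x_0)<\tilde T_0$. Since $T$ and $\tilde T$ are 1-Lipschitz, it follows that $|T_0-\tilde T_0|<|x_0-\tilde x_0|$. This is a contradiction. ∎

*Proof of (b).* The set of blow-up data is open, by Lemma 6. The condition that $m\le1$ on $I$ is open, by Lemma 7 and the compactness of $I$. It is dense by (a). ∎

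*Proof of (c).* Let $m(x_0)\ge2$ be even for $u=u^0$. We may assume that $\theta(x_0)=1$. Let $I$ be a compact interval centred at $x_0$ with $I\cap\mathcal S=\{x_0\}$. By (K4) and the local constancy of $\theta$ on $\mathcal R$, the solution $u$ has a positive soliton at every point of $I$. Write $T^\varepsilon$ for the blow-up time of $u^\varepsilon$.

Let $\varepsilon>0$. Lemma 8(i) gives $T^\varepsilon<T$ on $I$. By Lemma 8(ii), $u^\varepsilon$ then has no negative soliton at any point of $I$. So it has no characteristic point in $I$.

Now let $\varepsilon<0$. Since $u$ has a negative soliton at $x_0$, Lemma 8(ii) gives $T^\varepsilon(x_0)<T(x_0)$. By Lemma 8(i), $u^\varepsilon$ has no positive soliton at $x_0$. Thus $x_0$ is non-characteristic for $u^\varepsilon$, with sign $-1$.

For small $|\varepsilon|$, the endpoints of $I$ remain non-characteristic with sign $+1$. By (13), $u^\varepsilon$ has a characteristic point in $I$ on each side of $x_0$. If $m(x_0)=2$, Theorem 2(a) shows that there are exactly two, both simple. ∎

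## References

Statement numbers for [MZ3], [MZ4] and [AJZ] refer to the arXiv versions.

[AM] C. Antonini, F. Merle, *Optimal bounds on positive blow-up solutions for a semilinear wave equation*, Int. Math. Res. Not. (2001).

[Az] A. Azaiez, *Blow-up profile for the complex-valued semilinear wave equation*, Trans. Amer. Math. Soc. 367 (2015).

[AJZ] A. Azaiez, J. Jendrej, H. Zaag, *Scalar behavior for a complex multi-soliton arising in blow-up for a semilinear wave equation*, arXiv:2501.04505.

[CF] L. Caffarelli, A. Friedman, *Differentiability of the blow-up curve for one dimensional nonlinear wave equations*, Arch. Rational Mech. Anal. 91 (1985).

[CZ] R. Côte, H. Zaag, *Construction of a multisoliton blowup solution to the semilinear wave equation in one space dimension*, Comm. Pure Appl. Math. 66 (2013).

[HZ] M. A. Hamza, H. Zaag, *Blow-up behavior for the Klein–Gordon and other perturbed semilinear wave equations*, Bull. Sci. Math. 137 (2013).

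[KL] I. Kadar, W. Li, *Scattering and stability for ODE-type blow-up surfaces for focusing nonlinear wave equations*, arXiv:2602.02715.

[MZ1] F. Merle, H. Zaag, *Existence and universality of the blow-up profile for the semilinear wave equation in one space dimension*, J. Funct. Anal. 253 (2007).

[MZ2] F. Merle, H. Zaag, *Openness of the set of non-characteristic points and regularity of the blow-up curve for the 1D semilinear wave equation*, Comm. Math. Phys. 282 (2008).

[MZ3] F. Merle, H. Zaag, *Existence and classification of characteristic points at blow-up for a semilinear wave equation in one space dimension*, Amer. J. Math. 134 (2012); arXiv:0811.4068.

[MZ4] F. Merle, H. Zaag, *Isolatedness of characteristic points at blowup for a 1-dimensional semilinear wave equation*, Duke Math. J. 161 (2012), 2837–2908; arXiv:1010.0618.

[MZ5] F. Merle, H. Zaag, *Blow-up behavior outside the origin for a semilinear wave equation in the radial case*, Bull. Sci. Math. 135 (2011).

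[Z] H. Zaag, *Soliton resolution at blow-up for the subconformal nonlinear wave equation*, Proceedings of the ICM 2026; arXiv:2609.17245.
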